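\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newenvironment{remark}{\refstepcounter{equation}\trivlist
\item[\hskip\labelsep{\bfseries Remark \theequation.}]}{\endtrivlist}
\newenvironment{demo}[1][]{\par\noindent\textbf{Proof#1: }}
{\hfill\rule{0.5em}{0.5em}\par\vspace{2mm}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\W}{\mathcal W}
\newcommand{\PP}{\mathcal P}
\newcommand{\de}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hess}{Hess}

\title{The infimum of the Weyl functional and the Pontryagin numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

{\small
\textsc{Abstract.---}
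Let $\nu(M)$ be the infimum of $\int_M|W|^{n/2}$ over the metrics of a closed
$n$-manifold $M$, where $W$ is the Weyl tensor. Kobayashi observed that
$\nu(M)>0$ when a Pontryagin number of $M$ is nonzero. We prove that for
$5\leq n\leq17$ there is no other obstruction, whatever the fundamental group:
$\nu(M)$ depends only on the Pontryagin numbers, and it vanishes if they do or
if $M$ is not orientable. In every higher dimension, a manifold without this
obstruction has metrics of arbitrarily small energy after connected sum with
$8$-connected boundaries of parallelizable manifolds.

Keywords: Weyl functional, conformally flat manifolds, surgery, hyperbolic
manifolds.

\medskip
\textsc{Résumé.---}
En dimension $5\leq n\leq17$, nous montrons que l'infimum de la fonctionnelle de
Weyl d'une variété fermée ne dépend que de ses nombres de Pontryagin, et qu'il
s'annule avec eux. Une version stable vaut en toute dimension supérieure.
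}

\section{Introduction}

Conformally flat metrics are an exceptional case of the Yamabe problem, and few
closed manifolds carry one. N.~Kuiper \cite{ku49} proved that the sphere is the
only simply connected example. R.~Schoen and S.-T.~Yau \cite{sy88} showed that
those of positive scalar curvature are quotients of domains of the sphere, and
obtained the positive mass theorem for them. In even dimension, P.~Jammes
\cite{ja08} derives the latter from the Weitzenböck formula in middle degree,
which involves only the scalar curvature and the Weyl tensor $W$. These
arguments use the exact equation $W=0$. To measure how far the topology of a
closed $n$-manifold keeps its metrics from solving it, one considers
\begin{equation}\label{intro:nu}
\W(g)=\int_M|W_g|^{n/2}\,\de v_g,\qquad \nu(M)=\inf_g\W(g).
\end{equation}
The energy $\W(g)$ depends only on the conformal class of $g$.

In dimension~4, M.~Atiyah, N.~Hitchin and I.~Singer \cite{ahs78} bounded $\nu$
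from below by the signature. O.~Kobayashi \cite{ko85} studied $\nu$ in all
dimensions. It is subadditive under connected sum, and it vanishes when there is
a free circle action. Since the Pontryagin forms are polynomials in $W$, the
Pontryagin numbers of an oriented manifold satisfy
\begin{equation}\label{intro:pont}
|p_I(M)|\leq C_n\,\nu(M).
\end{equation}
Further lower bounds for $\W$ were found in dimension~4 by M.~Gursky
\cite{gu98} and C.~LeBrun \cite{le15}, under assumptions on the conformal class.

In the opposite direction, one can lower the energy by changing the topology.
C.~Taubes \cite{ta92} makes any closed oriented 4-manifold anti-self-dual by
blowing up many points. M.~Kapovich \cite{ka04} makes a spin 4-manifold
conformally flat by a connected sum. A.~Malchiodi and F.~Malizia
\cite{mm25,mm26} decrease the energy through a single connected sum, again in
dimension~4. Our purpose is to show that in higher dimension
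(\ref{intro:pont}) is the only obstruction, and that up to dimension 17 the
manifold need not be changed.

\begin{theo}\label{intro:th}
Let $M$ be a closed connected manifold of dimension $5\leq n\leq17$. If $M$ is
oriented, $\nu(M)$ depends only on its Pontryagin numbers, and $\nu(M)=0$ if and
only if they all vanish. If $M$ is not orientable, then $\nu(M)=0$.
\end{theo}

In this range $\nu$ therefore vanishes identically unless $4$ divides $n$, and
by subadditivity it is always comparable to $\sum_I|p_I|$. When $\nu(M)=0$,
rescaling the metrics $(|W_g|^2+\eta)^{1/2}g$ gives metrics of volume one whose
Weyl tensor is uniformly as small as we wish.

Theorem~\ref{intro:th} follows from two results that hold in every dimension
$n\geq5$. Let $\PP$ be the class of closed connected $n$-manifolds that bound a
compact parallelizable manifold. It contains $S^n$ and $S^1\times S^{n-1}$ and
is closed under connected sum.

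\begin{theo}\label{intro:stable}
Let $M$ and $M'$ be closed connected oriented manifolds of dimension $n\geq5$
with the same Pontryagin numbers. For every $\eps>0$ there is $N\in\PP$ such
that $\nu(M\#N)\leq\nu(M')+\eps$. If instead $M$ is not orientable, there is
$N\in\PP$ such that $\nu(M\#N)\leq\eps$. For $n\geq18$ one can take $N$
$8$-connected.
\end{theo}

\begin{theo}\label{intro:surg}
In dimension $n\geq5$, a surgery along a sphere of dimension
$k\leq\min(8,\frac n2)$ does not increase $\nu$.
\end{theo}

We do not know how to remove $N$ when $n\geq18$. The bound $k\leq8$ comes from
the lattice $E_8$, and enters only in Lemma~\ref{lem:e8}.

As in \cite{ta92}, Theorem~\ref{intro:stable} is proved by modifying many small
balls, in which the problem is linear. There we concentrate the curvature along
subspaces of codimension two, in the manner of Regge \cite{re61}, and we replace
most of these subspaces and of their intersections by hyperbolic manifolds. Only
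isolated intersection points remain, and they cancel against their mirror
images. Theorem~\ref{intro:surg} combines Nash's spirals \cite{na54}, collapse
\cite{cg86}, Ivan\v si\'c's hyperbolic link in $S^4$ \cite{iv04,ma24} and
right-angled polyhedra akin to those of \cite{pv05,imm24}. The passage from
surgery to bordism is modelled on \cite{gl80}.

\section{Proof}

We fix $n\geq5$, put $p=\frac n2$, and choose a smooth function
$\chi:\R\to[0,1]$ equal to $0$ on $(-\infty,\frac34]$ and to $1$ on
$[1,\infty)$. If $(y,z)\in\R^k\times\R^{n-k}$ and $s=|z|$, dividing the
Euclidean metric by $s^2$ gives a conformal identification
\begin{equation}\label{eq:prod}
\R^n\setminus\R^k\simeq\HH^{k+1}\times S^{n-k-1},
\end{equation}
where $(y,s)$ are half-space coordinates on $\HH^{k+1}$. In particular, the
product of a hyperbolic manifold and a unit sphere is conformally flat.

\subsection{The linear problem}

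Let $g_0$ be conformally flat and let $h$ be a field of symmetric endomorphisms,
which we identify with a 2-tensor by means of $g_0$. We denote by $W'(h)$ the
derivative at $t=0$ of the Weyl tensor of $g_0+th$. The density
$|W'(h)|^p\de v$ is conformally invariant, and we call its integral $J(h)$. The
operator $W'$ vanishes on the \emph{gauge terms} $\mathcal L_\xi g_0+fg_0$.

To an algebraic Weyl tensor $w$ on $\R^n$ we associate
$(H_w)_{ij}=-\frac13w_{ikjl}x^kx^l$, so that $W'(H_w)=w$. In conformal normal
coordinates, a metric is $g_{\rm eucl}+H_w+O(|x|^3)$, where $w$ is its Weyl
tensor at the origin \cite{lp87}. In the same way, any $h$ is equal near a point
to $H_w+O(|x|^3)$ plus a gauge term, where $w$ is the value of $W'(h)$.

A \emph{filling} of $w$ is a compact connected conformally flat manifold $X$,
with a smooth field $h$, subject to three conditions.
\begin{itemize}
\item One boundary component has a collar identified with a collar of $S^{n-1}$
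in the unit ball, and there $h=H_w$.
\item The other components, called \emph{holes}, have collars identified with
round cylinders $S^{n-1}\times[0,a)$, on which $h$ is the pull-back of a tensor
of $S^{n-1}$.
\item The manifold $\hat X$ obtained by capping all the components with balls is
in $\PP$.
\end{itemize}
Both the conformal structure and $h$ extend smoothly to the double of $X$ along
its holes. Let $Q(w)$ be the infimum of $J(h)$ over the fillings of $w$. A
filling can be put in place of a ball of radius $\delta$ on which the field is
$H_w$. This multiplies $h$ by $\delta^2$ and $J(h)$ by $\delta^n$. We are going
to show that $Q=0$.

\begin{lem}\label{lem:vitali}
The zero set of $Q$ is a closed $O(n)$-invariant cone. If $(X,h)$ is a filling
of $w$ and $W'(h)$ lies in this cone at every point outside a closed set $F$,
then $Q(w)\leq\int_F|W'(h)|^p\de v$.
\end{lem}

\begin{demo}
Invariance and homogeneity are clear. If $|w-w'|\leq\theta^2$, we put a filling
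of $w'$ in the ball of radius $1-\theta$ and interpolate between $H_{w'}$ and
$H_w$ in the remaining shell. There $W'$ is bounded independently of $\theta$,
so $Q(w)\leq Q(w')+C\theta$, and the cone is closed.

Let $\eps>0$ and let $x\notin F$ be an interior point, at which $W'(h)=w'$.
After adding a gauge term we have $h=H_{w'}+O(|x|^3)$ in a flat chart centred at
this point. The same interpolation allows us to modify any sufficiently small
ball $B$ around $x$ so that its contribution to $J$ is at most $\eps\vol B$. By
Vitali's theorem, finitely many disjoint such balls cover $X\setminus F$ up to
a set of volume $\eps$. The result is a filling of $w$, since $\hat X$ has
changed by connected sums with elements of $\PP$. We let $\eps$ tend to $0$.
\end{demo}

The next lemma will replace a large flat disc of dimension $k$ at a cost which
is small compared with its area. Let $D_R\subset\R^k$ be the closed disc of
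radius $R$. Let $U_R\subset\HH^{k+1}$ be the set of points $(y,s)$ at Euclidean
distance greater than $1$ from $D_R$, and let $U_R'\subset U_R$ be the set where
$|y|\geq R+4$ or $s\geq2$.

\begin{lem}\label{lem:plug}
Let $k\geq1$. For every $R\geq2$ there are a stably parallelizable convex
cocompact manifold $Y=\HH^{k+1}/\Gamma$, in which $U_R$ embeds, and a smooth
function $\psi$ on $Y$ with the following properties. On $U_R'$ we have
$\psi=\chi(s/2)$. On $Y\setminus U'_R$, the support of $\psi$ is relatively
compact in $Y$, we have $\|\psi\|_{C^2}\leq C$, and the support of $\de\psi$ has
volume at most $CR^{k-1/2}$. The constant $C$ depends only on $k$.
\end{lem}

\begin{demo}
Let $\Pi$ be the hyperplane $|y|^2+s^2=R^2$ and $o=(0,R)$. The orthogonal
projection of $(y,s)$ on $\Pi$ is at a distance $d$ from $o$ given by
\[
1-\tanh d=\frac{(|y|-R)^2+s^2}{R^2+|y|^2+s^2}.
\]
On $U_R$ this is at least $1/(5R^2)$. Hence, for some $\rho=\log R+O(1)$, the
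set $U_R$ projects into the ball $B_\rho\subset\Pi$ centred at $o$. Its part
below $\Pi$, where $s>1$, lies within distance $\rho$ of $\Pi$.

We fix, independently of $R$, a torsion-free cocompact arithmetic lattice
$\Gamma_0$ of $\HH^{k+1}$ defined by a quadratic form, and a pointed rational
hyperplane, which we identify with $(\Pi,o)$ by an isometry. The subgroup
$\Delta_0$ preserving $\Pi$ and its sides is cocompact on $\Pi$. After passing
to a subgroup of finite index, $\HH^{k+1}/\Gamma_0$ is stably parallelizable
\cite{su79}, and $\Gamma_0$ is the fundamental group of a compact special cube
complex \cite{bhw11}. Its quasiconvex subgroups are then separable \cite{hw08}.

We first find a subgroup of $\Delta_0$ of controlled index, by the method of
\cite{bhp15}. Let $A$ be the set of $\gamma\in\Delta_0$ with
$d(o,\gamma o)\leq\rho+\operatorname{diam}(\Pi/\Delta_0)$. It has at most
$C\vol B_\rho\leq CR^{k-1/2}$ elements, and it is quasiconvex in $\Gamma_0$ with
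a constant independent of $\rho$. Its convex hull in the universal cover of the
cube complex thus lies within bounded distance of it \cite{ha08}, and has at
most $C|A|$ vertices. By canonical completion \cite{hw08}, this hull embeds in a
cover whose degree is at most its number of vertices. So $\Delta_0$ has a
subgroup $\Delta$ of index at most $C|A|$ modulo which the elements of $A$ are
distinct. The ball $B_\rho$ then embeds in $Z=\Pi/\Delta$, and
$\vol Z\leq CR^{k-1/2}$.

Since $\Delta$ is separable, the $\rho$-neighbourhood of $Z$ in
$\HH^{k+1}/\Delta$ embeds in a finite cover of $\HH^{k+1}/\Gamma_0$. We cut this
cover along $Z$ and keep the component $Y_0$ on the lower side. Its boundary
consists of one or two copies of $Z$. Attaching funnels to them gives a complete
manifold $Y$, in which $U_R$ embeds by the first paragraph. We set
\[
\psi=1-\chi\bigl(d(\cdot,Y_0)\bigr)\bigl(1-\chi(s/2)\bigr),
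\]
where $\chi(s/2)$ is extended by zero outside the horoball
$\{s>1\}\subset U_R$. If $|y|\geq R+4$ and $s\leq2$, the distance to $\Pi$
exceeds $1$, so $\psi=\chi(s/2)$ on $U_R'$. Elsewhere $\de\psi$ is supported in
the first unit of length of the funnels and in the set
$\{1\leq s\leq2,\ R-2\leq|y|\leq R+4\}$, whose volumes are $O(\vol Z)$ and
$O(R^{k-1})$.
\end{demo}

Let $k\leq n-2$. The group $\Gamma$ acts on $S^n$, and the quotient of its
domain of discontinuity is a closed conformally flat manifold. By
(\ref{eq:prod}), it is the union of $Y\times S^{n-k-1}$ and of the conformal
boundary of $Y$. It is diffeomorphic to $\partial(Y_0\times D^{n-k})$, so it
belongs to $\PP$. It contains the complement in $S^n$ of the closed
1-neighbourhood of $D_R$. We can therefore substitute the rest of this manifold
for that neighbourhood. We call this \emph{plugging} the disc. Topologically it
is a connected sum.

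\begin{lem}\label{lem:Q}
For every algebraic Weyl tensor $w$, we have $Q(w)=0$.
\end{lem}

\begin{demo}
Call a Weyl tensor \emph{simple} if it is the Weyl part of a Kulkarni--Nomizu
product $(e\otimes e)\wedge A$, with $e$ a vector and $A$ symmetric. Say that
it has \emph{rank at most $r$} if it is a sum of $r$ simple tensors. The Weyl
tensors form an irreducible $O(n)$-module, so they all have finite rank.

Simple tensors arise as follows. Let $S$ be an affine subspace of codimension
two, $(\rho,\vartheta)$ polar coordinates around it, and $f$ a function
invariant under the rotations about $S$. The perturbation
$f\rho^2\de\vartheta^2$ turns $\R^n\setminus S\simeq\HH^{n-1}\times S^1$ into a
warped product over $\HH^{n-1}$. Therefore
\begin{equation}\label{eq:simple}
W'(f\rho^2\de\vartheta^2)\ \text{ is a multiple of the Weyl part of }\
\de\vartheta^2\wedge\Hess_{\HH^{n-1}}f.
\end{equation}
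It is simple, and it vanishes where $f$ is locally constant.

Clearly $Q(0)=0$. We assume that $Q$ vanishes in rank at most $r-1$, and take
$w=w_1+\dots+w_r$, where $w_i$ is the Weyl part of $(e_i\otimes e_i)\wedge A_i$
and $|e_i|=1$. We work in a large ball $B_\ell$, and call \emph{bad} a closed
set outside which $W'(h)$ has rank at most $r-1$. By Lemma~\ref{lem:vitali} and
scaling, it is enough to find fillings of $B_\ell$ in which the integral of
$|W'(h)|^p$ over a bad set is an arbitrarily small multiple of $\ell^n$.

\smallskip
\emph{Step 1: concentration of the curvature.}
Only the restriction of $A_i$ to $e_i^\perp$ matters. Let $(f_{ia})_{1\leq a<n}$
be an orthonormal basis diagonalizing it, and $P_{ia}$ the plane spanned by
$e_i$ and $f_{ia}$. Then $w$ is the Weyl part of $\sum c_{ia}R_{ia}$ for some
real numbers $c_{ia}$, where $R_{ia}$ is the curvature tensor of
$S^2\times\R^{n-2}$ with $S^2$ tangent to $P_{ia}$. Given $\tau_i\in[0,1]^n$,
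the \emph{sheets of the $i$-th family} are the subspaces
\[
S=\tau_i+\bigl(j+\tfrac an\bigr)e_i+j'f_{ia}+P_{ia}^\perp,
\qquad j,j'\in\Z,\quad 1\leq a<n.
\]
Two sheets of one family are at distance at least $\frac1n$. For
$\delta<\frac1{4n}$ we put
\begin{equation}\label{eq:hS}
h_S=-\frac{c_{ia}}\pi\,\chi(\rho/\delta)\,\rho^2\de\vartheta^2 .
\end{equation}
As a perturbation of the plane $P_{ia}$, this has a linearized Gauss curvature
$K_S$ supported in $\{\rho\leq\delta\}$, of integral $c_{ia}$. The sum of the
$K_S$ over $j,j'$ is thus periodic with mean $c_{ia}$. Its difference with
$c_{ia}$ is the linearized curvature of $u_{ia}g_{P_{ia}}$ for a periodic
function $u_{ia}$. We set $h^0=H_w+\zeta\sum u_{ia}g_{P_{ia}}$, where
$\zeta=\chi(\ell-|x|)$.

On $B_{\ell-1}$, up to a gauge term, $h^0$ has the same linearized Riemann
tensor as the sum of all the $h_S$. At each point, at most one sheet of each
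family contributes. By (\ref{eq:simple}), the rank of $W'(h^0)$ is at most $r-1$
except in the set $F$ of points within distance $\delta$ of a sheet of every
family. For fixed $\delta$, a shell of bounded width along $\partial B_\ell$
contributes $O(\ell^{n-1})$ to $J(h^0)$.

\smallskip
\emph{Step 2: the case $2r>n$.}
Choose the $\tau_i$ independently at random. A given point lies in $F$ with
probability at most $C\delta^{2r}$, so for some choice
$\vol(F\cap B_\ell)\leq C\delta^{2r}\ell^n$. On $B_{\ell-1}$ we have
$|W'(h^0)|\leq C\delta^{-2}$. The bad set therefore contributes at most
$C\delta^{2r-n}\ell^n+C(\delta)\ell^{n-1}$. We let $\ell\to\infty$, then
$\delta\to0$.

\smallskip
\emph{Step 3: the case $2r\leq n$.}
Since the zero set of $Q$ is closed, we may rotate each $w_i$ slightly and
assume that $P_{1a_1},\dots,P_{ra_r}$ are in direct sum for all choices of the
$a_i$. Any $r$ sheets, one from each family, then meet along an affine subspace
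$E$ of dimension $k=n-2r$. These subspaces are at distance at least $\frac1n$
from each other, and $O(\ell^{2r})$ of them meet $B_\ell$.

Near one of them we use coordinates $(y,z)\in E\times E^\perp$ and $s=|z|$.
There is $\kappa\in(0,1)$, depending only on the planes, such that each point
outside $E$ is at distance greater than $\kappa s$ from one of the $r$ sheets
through $E$. We fix $\delta$ with $3\delta/\kappa<\frac1{4n}$. From now on,
constants may depend on $\delta$ but not on $\ell$. On a convex set, a field
whose linearized Riemann tensor vanishes is a gauge term. So we may assume that
$h^0=\sum_{S\supset E}h_S$ on $B_{\ell-2}\cap\{s\leq\frac1{4n}\}$.

We now make the tubes around the sheets conical near $E$. Choose a smooth
function $b$, with $0<b(t)\leq\min(\delta,\kappa t)$ for $t>0$, equal to
$\kappa t$ for $t\leq\delta/2\kappa$ and to $\delta$ for $t\geq2\delta/\kappa$.
In (\ref{eq:hS}), replace $\delta$ by $b(t_S)$, where $t_S\leq s$ is the
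distance from $E$ to the orthogonal projection of the point on $S$. Let
$h^\sharp$ be the sum of the resulting fields over $S\supset E$. It is smooth
outside $E$ and depends only on $z$. It has three properties.
\begin{itemize}
\item It coincides with $\sum_{S\supset E}h_S$ for $s\geq3\delta/\kappa$.
\item The rank of $W'(h^\sharp)$ is at most $r-1$ everywhere. Indeed
(\ref{eq:simple}) still applies to each term, and the term of $S$ contributes
only within distance $\kappa s$ of $S$.
\item For $s\leq s_0=\delta/2\kappa$ it is invariant under dilations of $z$ and
tangent to the spheres of $E^\perp$. In the product (\ref{eq:prod}) it is
therefore the pull-back of a tensor of $S^{2r-1}$.
\end{itemize}

If $k=0$, then for each point $E\in B_{\ell-3}$ we replace $h^0$ by $h^\sharp$
near $E$ and remove the ball $\{s<s_0/2\}$. This creates a hole. The bad set is
now contained in a shell of bounded width, and we are done.

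If $k\geq1$, we take $s_0/3$ as the unit of length in the coordinates $(y,z)$.
Let $D_R=E\cap\bar B_{\ell-3}$, centred at $y=0$. If $R\geq2$ we plug this disc,
and we replace $h^0$ near it by
\[
(1-\beta)\,h^0+\beta\,\psi\,h^\sharp .
\]
Here $\psi$ is given by Lemma~\ref{lem:plug}, and $\beta=1-\chi(|y|-R-4)$,
extended by $1$ on the plug. The third property defines $h^\sharp$ on
$Y\times S^{2r-1}$. The new field is smooth, because $\psi$ vanishes near what
remains of $E$ and near the conformal boundary in the plug. The rank can exceed
$r-1$ in the modified region only where $\beta$ or $\psi$ is not locally
constant. The part $R+4\leq|y|\leq R+5$ contributes $O(R^{k-1})$, and the rest
contributes $O(R^{k-1/2})$ by Lemma~\ref{lem:plug}. The untreated part of $F$
lies in a shell of bounded width along $\partial B_\ell$. Summing over $E$, the
bad set contributes $O(\ell^{2r}\ell^{k-1/2})=O(\ell^{n-1/2})$.
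\end{demo}

\begin{remark}
Holes are created only when $r=\frac n2$. When $4$ divides $n$, this is the
first rank at which a Pontryagin form of top degree can be nonzero, since the
curvature 2-forms of $(e\otimes e)\wedge A$ are all divisible by $e$.
\end{remark}

\subsection{Cancellation of mirror images}

Let $\mathcal S$ be the quotient by $SO(n)$ of the unit sphere of algebraic Weyl
tensors, and $\iota$ the involution of $\mathcal S$ induced by a reflection. On
a compact oriented Riemannian manifold, the map $W/|W|$ pushes $|W|^p\de v$
forward to a measure $\mu_g$ on $\mathcal S$, of mass $\W(g)$. We put
$o(g)=\mu_g-\iota_*\mu_g$, and write $\|o(g)\|$ for the mass of its positive
part, so that $\|o(g)\|\leq\W(g)$. On a non-orientable manifold we use $O(n)$ in
place of $SO(n)$, and then $o(g)=0$.

\begin{lem}\label{lem:mirror}
Let $(M,g)$ be closed, and either oriented or connected and non-orientable. Let
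$M^\#$ be the connected sum of its components. For every $\eps>0$ there is
$N\in\PP$ with $\nu(M^\#\#N)\leq\|o(g)\|+\eps$.
\end{lem}

\begin{demo}
Fix a small $\theta>0$. Take a finite Borel partition of $\mathcal S$ into sets
$\mathcal S_j$ of diameter less than $\theta^2/2$ that are permuted by $\iota$.
For each $j$, choose a tensor $w_j$ representing a point of $\mathcal S_j$ and,
by Lemma~\ref{lem:Q}, a filling $(X_j,h_j)$ of $w_j$ with $J(h_j)<\theta$.

If $\iota\mathcal S_j\neq\mathcal S_j$, we match subsets of equal energy, as
large as possible, in the preimages of these two sets. Otherwise we split the
preimage of $\mathcal S_j$ into two halves of equal energy and match these. The
energy left unmatched is at most $\|o(g)\|$. With an arbitrarily small loss, we
replace the matched sets by disjoint compact subsets, and then by small disjoint
open neighbourhoods of these. After a conformal change, $|W|=1$ on these open
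sets, so that energy is volume.

Up to an arbitrarily small volume, each open set is a disjoint union of almost
Euclidean cubes of a common, arbitrarily small size. We keep equally many cubes
in two matched sets. In all of them we place the same finite pattern of disjoint
balls, filling almost all of a cube. We obtain pairs of disjoint small balls of
equal radii, outside which the energy is at most $\|o(g)\|+\theta$. At the
centres $x,x'$ of a pair there are frames in which both Weyl tensors are within
$\theta^2$ of the same $w_j$. If $M$ is oriented, these frames have opposite
orientations.

In the corresponding conformal normal coordinates, we may take the two balls to
be coordinate balls of a common radius $(1+\theta)\delta$. We remove the
concentric balls of radius $\delta$, and insert the double of $X_j$ along its
holes with the conformal class of $g_0+\delta^2h_j$. In the two shells we
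interpolate between $g_{\rm eucl}+H_{w_j}$ and $g$. As $\delta\to0$, the double
has energy $\delta^n(2J(h_j)+o(1))$, and the shells have energy at most
$C\theta\delta^n$ with $C=C(n)$. The sum of the $\delta^n$ is at most $C\W(g)$.
The total energy is thus at most $\|o(g)\|+\theta+C\theta\W(g)$.

Topologically, we have taken connected sums with copies of the $\hat X_j$ and of
their mirror images, and attached one handle for each hole. If $M$ is oriented,
the handles are oriented, by the choice of frames. If $M$ is not orientable,
attaching a handle of either kind is a connected sum with $S^1\times S^{n-1}$.
The connected sum of the components of the new manifold is therefore
$M^\#\#N$ with $N\in\PP$, and we conclude by subadditivity of $\nu$.
\end{demo}

Let $\mathcal G$ be the set of the measures $o(g)$, where $g$ is a metric on a
finite disjoint union of oriented standard spheres. It is a group, since
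reversing the orientation changes the sign of $o$.

\begin{lem}\label{lem:bord}
For a closed oriented manifold $(M,g)$, the class of $o(g)$ modulo $\mathcal G$
depends only on the Pontryagin numbers of $M$.
\end{lem}

\begin{demo}
Suppose that $g$ and $g'$ differ only in the interior of a closed coordinate
ball. Extend their restrictions to this ball to two metrics of $S^n$ that agree
outside it. This shows that $o(g)-o(g')\in\mathcal G$. By a partition of unity,
any two metrics are joined by finitely many such changes, so the class does not
depend on $g$.

In a surgery, we may give $S^k\times D^{n-k}$ and $D^{k+1}\times S^{n-k-1}$
metrics invariant under $O(k+1)\times O(n-k)$. Each piece then has an
orientation-reversing isometry and contributes nothing to $o$. We thus obtain a
homomorphism defined on the oriented bordism group.

A class whose Pontryagin numbers vanish is a torsion class, and every torsion
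class contains a manifold with an orientation-reversing involution
\cite{wa60,ro72}. (Wall's generators of the torsion are bundles over tori, and
the involution acts on a Dold manifold factor of the fibre.) An invariant metric
on that manifold has $o=0$.
\end{demo}

\begin{demo}[ of Theorem \ref{intro:stable}]
In the non-orientable case we apply Lemma~\ref{lem:mirror} to any metric. In the
oriented case, let $g'$ be a metric on $M'$ with $\W(g')\leq\nu(M')+\eps/2$. By
Lemma~\ref{lem:bord}, the union of $M$ and of some spheres has a metric $g$ with
$o(g)=o(g')$. Since $\|o(g')\|\leq\W(g')$, Lemma~\ref{lem:mirror} provides $N$.

If $n\geq18$, framed surgeries along spheres of dimension at most $8$ make $N$
$8$-connected and keep it in $\PP$ \cite{km63}. They do not increase
$\nu(M\#N)$ by Theorem~\ref{intro:surg}, whose proof below is independent of
what precedes.
\end{demo}

\subsection{Surgery}

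The first step is to make the metric round near the surgery sphere.

\begin{lem}\label{lem:nash}
Let $\Sigma$ be a framed embedded sphere of dimension $k\leq\frac n2$ in a closed
manifold $(M,g)$, and let $\eps>0$. After an isotopy of $\Sigma$ and of its
framing, there is a metric of energy at most $\W(g)+\eps$ for which a
neighbourhood of $\Sigma$ is conformal to a neighbourhood of a great sphere
$S^k\subset S^n$ with its standard framing.
\end{lem}

\begin{demo}
Let $g'$ be a metric defined near $\Sigma$ and equal to $g$ on $TM|_\Sigma$. We
claim that $g$ can be replaced by $g'$ near $\Sigma$ at an arbitrarily small
cost. Let $s$ be the distance to $\Sigma$, and consider
$g+\chi(\log s/\log\delta)(g'-g)$ for small $\delta$. Since $g'-g=O(s)$, this
metric is $C^0$-close to $g$ and bounded in $C^1$. Its curvature is at most
$C+C/(s|\log\delta|)$ for $\delta\leq s\leq\delta^{3/4}$, and is bounded
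elsewhere. As $n-k\geq p>1$, the energy of the modified region is at most
\[
o(1)+C|\log\delta|^{-p}\int_\delta^1s^{n-k-1-p}\,\de s
\leq o(1)+C|\log\delta|^{1-p}.
\]
This proves the claim. If the metric $\gamma$ induced on $\Sigma$ is round, or
if $k=0$, the lemma follows: we identify the normal bundles by an orthonormal
framing and take for $g'$ a round metric.

In general, let $\gamma_1>\gamma$ be a round metric of large radius. As in
\cite{na54}, $\gamma_1-\gamma$ is a finite sum of terms $a^2\de\xi^2$, where $a$
and $\xi$ are smooth functions on $\Sigma$. It suffices to add one such term. By
the claim, we may assume that the metric is the product $\gamma+g_{\rm eucl}$ on
a tube $\Sigma\times D^{n-k}(r)$. We change it into
$\gamma-\lambda^{-2}\de a^2+g_{\rm eucl}$ on the tube of radius $r/2$, by a
perturbation that tends to zero in $C^\infty$ as $\lambda\to\infty$. For large
$\lambda$, the graph of
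\[
\lambda^{-1}a\,(\cos\lambda\xi,\sin\lambda\xi,0,\dots,0)
\]
lies in this tube and is isotopic to $\Sigma$. Its induced metric is exactly
$\gamma+a^2\de\xi^2$.
\end{demo}

The second tool is collapse. A \emph{standard end} is the product of a
hyperbolic cusp $(T^j\times[0,\infty),\de t^2+e^{-2t}\gamma)$, $j\geq1$, with
the unit sphere $S^{n-j-1}$. Let $X$ be a conformally flat manifold, possibly
empty or disconnected, which is compact apart from finitely many ends conformal
to standard ones. In each end, mark one or more disjoint slabs
$T^j\times[a,b]\times S^{n-j-1}$ with $a>0$, each with the action of a circle
subgroup of $T^j$. Remove the slabs and everything beyond the last one, and call
the remaining compact manifold $X_0$. A \emph{thin closure} of $X$ is a closed
manifold $X_0\cup X_1$, where $X_1$ is a compact manifold with a free circle
action and the boundaries are glued equivariantly.

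\begin{lem}\label{lem:thin}
A thin closure of $X$ has conformal classes of arbitrarily small energy that
coincide with that of $X$ outside the ends.
\end{lem}

\begin{demo}
On the parts of $X_0$ lying in an end, we stretch the variable $t$ and use
metrics $\de t^2+\gamma(t)+g_{S^{n-j-1}}$ with $\gamma(t)$ flat. Let
$0<\eta<\delta$. We follow the cusp until $e^{-t}=\delta$. We then pass in unit
time to $\delta^2(\de\vartheta^2+\gamma')$, where $\vartheta\in\R/\Z$
parametrizes the circle of the next slab and $\gamma'$ is a fixed flat metric on
a complementary torus. Finally we shrink this circle exponentially from length
$\delta$ to length $\eta$, ending with a product collar. Between two slabs we
perform the last two moves backwards for the first slab, then forwards for the
second. The curvature is bounded independently of $\delta$ and $\eta$, and the
modified part has volume $O(\delta^j)$.

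For fixed $\delta$, choose on $X_1$ an invariant metric with orbits of length
one, which near the boundary is the product of the circle with the quotient
metric just constructed. We shrink the orbits to length $\eta$. The curvature
stays bounded and the volume is $O(\eta)$ \cite{cg86}. It remains to take
$\delta$ small, then $\eta$ small.
\end{demo}

We define in the same way, without the sphere factor, the thin closures $V$ of a
finite-volume hyperbolic manifold $Y$ with toral cusps. Then $V\times S^m$ is a
thin closure of $Y\times S^m$. If $\dim Y\geq3$, any Dehn filling of $Y$ is a
thin closure. If we remove an invariant tube around an orbit from each of two
thin closures and glue the boundaries, we get a thin closure of the disjoint
union. We call this a \emph{sum along orbits}.

We shall use the following theorem of Ivan\v si\'c \cite{iv04}, in the form
given by Martelli \cite{ma24}. There is a finite-volume hyperbolic 4-manifold
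$Y_I$ with five toral cusps of which $S^4$ is a Dehn filling. The reflection in
an equator of $S^4$ preserves the five core tori and acts isometrically on
$Y_I$. This equator contains one of the tori and cuts each of the others into
two annuli.

\begin{lem}\label{lem:seed}
The sphere $S^n$ is a thin closure with $X_1\neq\emptyset$.
\end{lem}

\begin{demo}
If $n$ is odd, take $X=\emptyset$ and the Hopf action. Let $n\geq6$ be even. The
part $Y^+$ of $Y_I$ lying in a closed hemisphere has finite volume and totally
geodesic boundary, and its five cusps have sections $T^2\times[0,1]$. Up to
homotopy, the hemisphere is obtained from $Y^+$ by attaching solid tori along
four of these 2-tori.

The group $\Gamma=\pi_1(Y^+)$ is geometrically finite, and its maximal parabolic
subgroups are the conjugates of these five groups of translations. Let it act on
$\HH^{n+1}$, with domain of discontinuity $\Omega\subset S^n$. By \cite{bo93},
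$X=\Omega/\Gamma$ is compact apart from five ends
$T^2\times(\R^{n-2}\setminus\text{ball})$, which are standard by
(\ref{eq:prod}). Truncating the cusps of $(\HH^{n+1}\cup\Omega)/\Gamma$ gives a
compact thickening of $Y^+$. Its boundary is $X$ with each end capped by
$T^2\times D^{n-2}$.

Along four of these caps we attach $(S^1\times D^2)\times D^{n-2}$, according to
the solid tori above. The result is a contractible $(n+1)$-manifold. It has a
spine of dimension at most $4\leq n-2$, so its boundary is simply connected. By
the $h$-cobordism theorem it is a ball. Its boundary $S^n$ is $X$ capped by
$T^2\times D^{n-2}$ and by four copies of $S^1\times D^2\times S^{n-3}$, and
these caps have free circle actions.
\end{demo}

\begin{lem}\label{lem:e8}
Let $2\leq k\leq\min(8,\frac n2)$ and $R>0$. There is a finite-volume hyperbolic
$(k+1)$-manifold with toral cusps, possibly disconnected, which contains an
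embedded ball of radius $R$ and has a thin closure $V$ with the following
properties: $V$ is simply connected, and it embeds in $S^{n+1}$ with trivial
normal bundle. For $k=2$ one can take $V=S^3$.
\end{lem}

\begin{demo}
For $k=2$, take a knot in $T^2\times[0,1]$ with hyperbolic complement
\cite{my82}, and the cover associated with $b\Z^2\subset\pi_1(T^2)$. For large
$b$ its two outer cusps contain balls of radius $R$. It is a link complement in
$T^2\times[0,1]$, so $S^3$ is one of its Dehn fillings. We now assume
$3\leq k\leq8$.

\smallskip
\emph{A right-angled polyhedron.}
Let $\Lambda$ be the set of $x\in\Z^8$ whose reduction modulo 2 lies in the
extended Hamming code. The words of this code have weight $0$, $4$ or $8$, and
any three positions lie in a word of weight $4$. The lattice $\Lambda$ is
$\sqrt2E_8$. Its squared norms are multiples of $4$, the closed balls of radius
$\sqrt2$ centred on it cover $\R^8$, and the open balls miss only a discrete set
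\cite{cs99}.

Write $x=(x',x'')\in\R^k\times\R^{8-k}$ and $\Lambda_k=\Lambda\cap\R^k$. The
open balls that meet $\R^k$ cut out \emph{large} balls, of radius $\sqrt2$, when
$x''=0$, and \emph{small balls of type $j$}, of radius $1$, when $x''=\pm e_j$.
The squared distance $d^2$ between two centres behaves as follows.
\begin{center}
\begin{tabular}{l|c|c|c}
 & orthogonal & tangent & disjoint\\ \hline
two large balls & $4$ & $8$ & $\geq12$\\
one large, one small & $3$ & & $\geq7$\\
two small, same type & & $4$ & $\geq8$\\
two small, different types & $2$ & & $\geq6$
\end{tabular}
\end{center}
The region $P\subset\HH^{k+1}$ above the corresponding hemispheres is therefore
a right-angled polyhedron. Its ideal points other than $\infty$ form a discrete
set. The horospherical section at each of them is a compact right-angled
Euclidean polyhedron, that is, a box.

We colour a small ball by its type, and a large ball by the class of its centre
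modulo $\Lambda'=\{2y:\ y\in\Z^k,\ \sum y_i\text{ even}\}$. Balls of the same
colour are never orthogonal. The colouring has two further properties.

(a) \emph{Two balls of the same colour are joined by a chain of tangent balls of
that colour.} For large balls, this holds because $\Lambda'$ is generated by
vectors of squared norm $8$. Small balls occur only if $k\leq7$. The centres of
those of a given type form a coset of $\Lambda_k$, which is then generated by
vectors of squared norm $4$.

(b) \emph{Two distinct colours are carried by some pair of orthogonal or tangent
balls.} Every nonzero class of $\Lambda_k/\Lambda'$ contains $2e_1$ or a vector
with entries in $\{0,\pm1\}$, since changing the sign of an entry $\pm1$ adds
the nonzero element of $2\Z^k/\Lambda'$. This vector has squared norm $4$ or
$8$, which settles the case of two large colours. Otherwise, let $I$ be the set
of the one or two small types involved. Some word of the code has support
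meeting $\{k+1,\dots,8\}$ exactly in $I$. If its weight is $8$, then
$I=\{k+1,\dots,8\}$, and any word of weight $4$ containing $I$ has the same
property. So we may take it of weight $4$. With suitable signs, it is the
difference of two points of $\Lambda$ defining orthogonal balls of the given
colours.

\smallskip
\emph{A manifold whose group is generated by parabolics.}
Let $G$ be the reflection group of $P$, $c$ the number of colours, and $K$ the
kernel of the homomorphism $G\to(\Z/2)^c$ defined by the colouring. It is
torsion-free. If $\sigma,\sigma'$ are the reflections in two tangent faces,
$\sigma\sigma'$ is parabolic. Let $K'\subset K$ be the normal subgroup of $G$
generated by these $\sigma\sigma'$ when the colours agree, and by their squares
when they differ. By (a) and (b), $G/K'$ is generated by $c$ commuting
involutions. Hence $K'=K$.

For an integer $b\geq1$, the translations $4b\Z^k$ preserve $P$ and its
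colouring. The manifold $Y=\HH^{k+1}/(K\rtimes4b\Z^k)$ is made of $2^c$ copies
of $P/4b\Z^k$, and its fundamental group is generated by parabolic elements. For
large $b$, the cusp at $\infty$ contains a ball of radius $R$. In a box section,
faces from different opposite pairs have different colours. The corresponding
cusp sections of $Y$ are thus products of $k$ circles, each made of two or four
intervals.

\smallskip
\emph{The closure.}
We fill the cusps at the level of the polyhedron, as in \cite{ma24}. Truncate
$P/4b\Z^k$. At $\infty$ attach $D^2\times T^{k-1}$. To each box
$[0,1]\times[0,1]^{k-1}$ attach the product with $[0,1]^{k-1}$ of a half disc or
of a quarter disc, according to whether the first two opposite faces have the
same colour or not. We get a manifold with corners $\bar P$, with coloured
faces. It retracts onto $D^2\times T^{k-1}$ and is therefore parallelizable.
Gluing $2^c$ copies of it gives a Dehn filling $\bar Y$ of $Y$. If $\rho_i$ is a
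defining function for the faces of colour $i$, then $\bar Y$ is cut out
transversally in $\bar P\times\R^c$ by the equations $y_i^2=\rho_i(x)$. So
$\bar Y$ is stably parallelizable.

In each cusp we mark $k$ more slabs, whose circles generate the fundamental
group of the cusp, and we choose an orbit in each. Along each of these orbits we
take the sum with a simply connected, stably parallelizable thin closure $V_0$.
Since $k\geq3$, this kills the orbits in the fundamental group and adds no
generator. The result $V_1$ is simply connected.

An orbit is framed by the action, and comparison with a stable framing of the
manifold gives an element of $\pi_1(SO)=\Z/2$. The sum is stably parallelizable
if these elements agree on the two sides. So we need both values to occur in
$V_0$. For $k\geq4$ we take $V_0=S^3\times S^{k-2}$, with the Hopf action on the
first factor and either the trivial action or a plane rotation on the second.
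For $k=3$ we take $V_0=S^4$, the filling of $Y_I$. On the straight circles of a
cusp of $Y_I$, the invariant is given by a homomorphism $\Z^3\to\Z/2$ that is
nonzero on the meridian, so it takes both values on primitive vectors. Thus we
can make $V_1$ stably parallelizable.

Finally, let $A$ be the complement in $V_1$ of an open tube around one more
orbit, and let $V=\partial(A\times[0,1])$ be its double. It is a simply
connected thin closure. The $(n+1)$-manifold $A\times[0,1]\times D^{n-k-1}$ is
parallelizable and has nonempty boundary, so it immerses in $\R^{n+1}$
\cite{hi61}. It has a spine of dimension at most $k$, and $2k<n+1$. By general
position a neighbourhood of the spine embeds, and hence so does the whole
manifold. This embeds $V$ with trivial normal bundle.
\end{demo}

\begin{demo}[ of Theorem \ref{intro:surg}]
We allow disconnected manifolds and argue by induction on $k$. Let $M_1$ be
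obtained from $M$ by surgery on a framed sphere $\Sigma$ of dimension $k$, and
put $m=n-k-1$. Apply Lemma~\ref{lem:nash} to an almost minimizing metric. If
$k=0$, we remove two small round balls and glue by an inversion, which adds no
energy.

Let $k\geq1$. By (\ref{eq:prod}), a punctured neighbourhood of $\Sigma$ is
conformal to $(\HH^{k+1}\setminus B_{R-2})\times S^m$ for some $R$, with
$\Sigma$ at infinity. Suppose that a closed conformal manifold contains
$B_R\times S^m$. We can then remove $B_{R-1}\times S^m$ from it, and substitute
what remains for $\Sigma\cup(\HH^{k+1}\setminus B_{R-1})\times S^m$ in $M$. The
conformal structures match and the energies add. We shall do this with a thin
closure whose ends start beyond the ball. By Lemma~\ref{lem:thin}, the resulting
manifold $M_2$ satisfies $\nu(M_2)\leq\nu(M)+\eps$, where $\eps>0$ was chosen
arbitrarily at the start.

If $k=1$, we first choose $R$ suitable for both framings of $\Sigma$. Let $Y$ be
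the complex plane minus $0$ and the $b$-th roots of unity. It is a cover of the
thrice-punctured sphere, and for large $b$ its cusp at $\infty$ contains a
hyperbolic ball of radius $R$. We close each end of $Y\times S^{n-2}$ with the
complement of a tube around an orbit in the sphere of Lemma~\ref{lem:seed}. A
circle in $S^n$ is unknotted, so this complement is $D^2\times S^{n-2}$, glued
by a map of linear sphere bundles. The piece inserted in $M$ is thus a linear
$S^{n-2}$-bundle over a disc. So $M_2$ is the result of a surgery on $\Sigma$,
whose framing differs from the one we started with by an element of $\Z/2$
depending only on the inserted piece. Starting with the appropriate framing, we
get $M_2=M_1$.

If $k\geq2$, we use $V\times S^m$, with $V$ given by Lemma~\ref{lem:e8}. For
$k=2$ the inserted piece is $D^3\times S^m$, so $M_2=M_1$. For $k\geq3$, let $T$
be the complement of an open tube around $V$ in $S^{n+1}$. Its boundary is
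$V\times S^m$. We regard $T$ as a cobordism, relative to the boundary, from
$(V\setminus B_{R-1})\times S^m$ to $B_{R-1}\times S^m$. Extended by a product,
it gives a cobordism from $M_2$ to $M_1$.

Since $m\geq2$, both $T$ and $S^m$ are simply connected. By Alexander duality,
$\tilde H_j(T)\simeq\tilde H^{n-j}(V)$. This group vanishes for $j<m$, is
generated by the meridian $S^m$ for $j=m$, and equals $H^k(V)\simeq H_1(V)=0$
for $j=m+1$. The pair $(T,B_{R-1}\times S^m)$ is therefore $(n-k)$-connected.

We now use a theorem of Wall \cite{wa71}. If a compact connected cobordism of
dimension $n+1$ is $r$-connected relative to one end, with $r\leq n-3$, it is
built on that end with handles of index greater than $r$. Seen from the other
end, the handles have index at most $n-r$. Here $r=n-k$, so $M_1$ is obtained
from $M_2$ by surgeries on spheres of dimension at most $k-1$, and possibly by
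adding disjoint spheres. By induction,
$\nu(M_1)\leq\nu(M_2)\leq\nu(M)+\eps$.
\end{demo}

\begin{demo}[ of Theorem \ref{intro:th}]
Let $N\in\PP$ and $r=\lceil\frac n2\rceil-1\leq n-3$. By framed surgery in the
interior, $N$ bounds an $r$-connected manifold \cite{km63}. Removing a ball
gives a cobordism between $N$ and $S^n$ that is $r$-connected relative to $S^n$.
By Wall's theorem, $S^n$ is obtained from $N$ by surgeries on spheres of
dimension at most $n-r-1=\lfloor\frac n2\rfloor$, and possibly by adding
disjoint spheres. These surgeries can be made away from a ball, so they turn
$M\#N$ into $M$. For $n\leq17$, Theorem~\ref{intro:surg} gives
\[
\nu(M)\leq\nu(M\#N).
\]
With Theorem~\ref{intro:stable}, this shows that $\nu(M)=0$ if $M$ is not
orientable. It also shows that $\nu(M)\leq\nu(M')$ whenever $M$ and $M'$ have
the same Pontryagin numbers, and equality follows by symmetry. If these numbers
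vanish we take $M'=S^n$ and obtain $\nu(M)=0$. The converse is
(\ref{intro:pont}).
\end{demo}

\end{document}
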